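\documentclass[12pt]{amsart}
\usepackage{amsfonts}
\usepackage{amssymb}
\usepackage{enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{quest}[theorem]{Question}
\numberwithin{equation}{section}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Var}{Var}

\begin{document}
\title[Lau's fixed point problem]{Amenable semigroups and a solution of Lau's fixed point problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a semitopological semigroup $S$ is left amenable if and only if every jointly weak$^{\ast}$ continuous nonexpansive action of $S$ on a nonempty weak$^{\ast}$ compact convex subset of a dual Banach space has a common fixed point. This solves a problem raised by A. T.-M. Lau in 1976. The fixed points form a nonexpansive retract, and for their existence it suffices that the set be star-shaped. Similar characterizations hold for $AP(S)$, $WAP(S)$ and $WAP(S)\cap LUC(S)$. For weakly compact convex sets, we show that a left invariant mean on $WLUC(S)$ implies the fixed point property $(G)$ of Lau and Zhang, whereas a left invariant mean on $WAP(S)$ does not.
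\end{abstract}

\maketitle

\section{Introduction}

Amenability of a semigroup can be recognized from the fixed points of its actions. By the theorems of Day \cite{Da} and Mitchell \cite{Mi}, a semitopological semigroup $S$ is left amenable exactly when all its jointly continuous affine actions on compact convex sets have fixed points. An invariant mean yields an invariant measure, and the barycenter of this measure is fixed. The second step fails for nonlinear actions, and a substitute for it has been found under various compactness assumptions. Lau \cite{La} treated nonexpansive actions on compact convex sets, where the relevant function space is $AP(S)$. Weakly compact convex sets were treated by Lau and Zhang \cite{LaZh1} for separable semigroups and by Wi\'{s}nicki \cite{Wi} in general.

In 1976 Lau asked whether left amenability of $S$ implies the following property $(F_{\ast})$: each jointly weak$^{\ast}$ continuous and norm nonexpansive action of $S$ on a weak$^{\ast}$ compact convex subset $K$ of a dual Banach space has a fixed point (see \cite[Problem 4]{La1}, \cite{La2}, \cite[Question 1]{LaZh2}). The known positive answers restrict either the set or the semigroup. They cover norm separable sets \cite{LaZh2} and, more generally, sets with the Radon--Nikod\'{y}m property \cite[Theorem 4.3]{Wi}. For arbitrary $K$, they cover commutative semigroups \cite{BoWi} and, by the recent work of Borzdy\'{n}ski \cite{Bor}, elementary amenable groups and finite left amenable semigroups. A general solution published in 2020 has been retracted \cite{Sa}, and the problem is recorded as open in \cite{Bor}.

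In this paper we answer Lau's question in the affirmative, with no restriction on $S$ or $K$ (Theorem \ref{Lau}). The answer follows from a fixed point theorem for compact star-shaped sets, proved in Section 3 (Theorem \ref{Main}), which contains the two general theorems of Wi\'{s}nicki \cite[Theorems 3.3 and 4.2]{Wi}. His method is to show that a minimal set carrying an invariant measure is norm compact, and this is false for general weak$^{\ast}$ compact sets. We change the measure instead. We contract it slightly towards a point of $K$, make it invariant again with the help of the mean, and repeat. After $n$ steps every continuous $1$-Lipschitz function has variance at most $(\diam K)^{2}/n$, so the limit is an invariant point mass.

Section 3 also settles two questions on weakly compact sets left open in \cite{Wi}. A left invariant mean on $WLUC(S)$ implies property $(G)$ (Theorem \ref{WLUC}), and $(F)$ does not imply $(G)$ (Theorem \ref{FG}). The latter is the remaining part of \cite[Problem 1]{LaZh4}. The resulting picture is shown below. The properties are defined in Section 2, and the two equivalences on the right are due to \cite{LaZh1, Wi}.
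{\small
\begin{equation*}
\begin{array}{ccccccc}
(F_{\ast})\Leftrightarrow
\begin{array}{c} LUC(S)\\ \text{has a LIM}\end{array}
& \Rightarrow & (G^{\ast}) &
\begin{array}{c}\Rightarrow\\ \not\Leftarrow\end{array}
& (F^{\ast}) & \Leftrightarrow &
\begin{array}{c} WAP(S)\cap LUC(S)\\ \text{has a LIM}\end{array}\\
\Uparrow & & \Uparrow & & \Uparrow & & \\
\begin{array}{c} WLUC(S)\\ \text{has a LIM}\end{array}
& \Rightarrow & (G) &
\begin{array}{c}\Rightarrow\\ \not\Leftarrow\end{array}
& (F) & \Leftrightarrow &
\begin{array}{c} WAP(S)\\ \text{has a LIM}\end{array}
\end{array}
\end{equation*}}

Section 4 deals with dual Banach spaces. Besides the solution of Lau's problem, it contains the corresponding characterizations for other subspaces of $C(S)$. It also extends Borzdy\'{n}ski's theorem on weak$^{\ast}$ closed nonexpansive retracts from elementary amenable groups to all left amenable discrete semigroups (Theorem \ref{retract}).

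Several ideas behind the proof have earlier sources. The principle that concentration of invariant measures produces fixed points is due to Gromov and Milman \cite{GrMi}, and concentration of invariant means on topological groups was studied by Schneider \cite{Sc}. The contractions we use are those of Halpern's iteration \cite{Ha}. Invariant means and their variances are also used, for a single uniformly Lipschitzian map in Hilbert space, in the recent preprint \cite{Ma}. What is new here is the estimate of Lemma \ref{var}, which obtains concentration from nonexpansiveness and amenability with no assumption on the geometry of the norm.

\section{Preliminaries}

All functions are real-valued, and complex vector spaces are regarded as real ones. This does not affect the existence of invariant means. Topological spaces are Hausdorff, and the sets on which semigroups act are nonempty.

Let $Z$ be a set and $A$ a linear subspace of $\ell^{\infty}(Z)$ containing the constants. A \emph{mean} on $A$ is a linear functional $\mu$ with $\inf f\leq\mu(f)\leq\sup f$ for all $f\in A$. Evaluation at $z$ is denoted by $\delta_{z}$. If $Z$ is a topological space, $C(Z)$ is the space of bounded continuous functions on $Z$. For compact $Z$ we identify the means on $C(Z)$ with the Radon probability measures and denote their set by $P(Z)$.

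Throughout, $S$ is a semitopological semigroup, so its multiplication is separately continuous. For $h\in\ell^{\infty}(S)$ put $L_{s}h(t)=h(st)$. We call a closed subspace $Y\subset\ell^{\infty}(S)$ \emph{admissible} if it contains the constants and $L_{s}Y\subset Y$ for all $s$. A mean $m$ on $Y$ is a left invariant mean (LIM) if $m\circ L_{s}=m$ for all $s$. We also write $m_{s}[h(s)]$ for $m(h)$.

A function $h\in C(S)$ belongs to $LUC(S)$, respectively $WLUC(S)$, if $s\mapsto L_{s}h$ is continuous for the norm, respectively weak, topology of $C(S)$. It belongs to $AP(S)$, respectively $WAP(S)$, if $\{L_{s}h:s\in S\}$ is relatively compact in the norm, respectively weak, topology. These spaces are admissible. Left amenability of $S$ means that $LUC(S)$ has a LIM. We use two theorems of Grothendieck \cite{Gr}.

\begin{enumerate}
\item[(Gr1)] If $K$ is compact, then a bounded subset of $C(K)$ that is compact for pointwise convergence is weakly compact. In particular, the two topologies agree on it.
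\item[(Gr2)] If $h\in WAP(S)$, then $\lim_{n}\lim_{k}h(s_{n}t_{k})=\lim_{k}\lim_{n}h(s_{n}t_{k})$ for all sequences in $S$ for which both sides exist.
\end{enumerate}

Given an action $(s,x)\mapsto sx$ of $S$ on $K$, we write $f\circ s$ for the function $x\mapsto f(sx)$ and $F(S)$ for the set of common fixed points. In the terminology of \cite{Wi}, $(S,K)$ is a \emph{dynamical system} if $K$ is a topological space and the action is separately continuous, and the system is \emph{continuous} if the action is jointly continuous. For compact $K$, the enveloping semigroup $E(S,K)$ is the closure in $K^{K}$ of the translations $x\mapsto sx$. The system is \emph{equicontinuous} if the family of translations is equicontinuous, and \emph{quasi-equicontinuous} if all members of $E(S,K)$ are continuous. The first property implies the second.

Let $(X,\tau)$ be a locally convex space and $Q$ a family of seminorms generating $\tau$. A map $T$ between subsets of $X$ is \emph{$Q$-nonexpansive} if $p(Tx-Ty)\leq p(x-y)$ for all $p\in Q$ and all $x,y$. An action is $Q$-nonexpansive if its translations are. We may and do assume that $Q$ is closed under finite maxima. To treat weak and weak$^{\ast}$ topologies together, we fix a subspace $\Gamma$ of the dual $X^{\ast}$ such that
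\begin{equation}\label{norming}
p(x)=\sup_{\varphi\in\Gamma_{p}}\varphi(x),\quad\text{where }\Gamma_{p}=\{\varphi\in\Gamma:|\varphi|\leq p\},
\end{equation}
for all $p\in Q$ and $x\in X$, and we put $\omega=\sigma(X,\Gamma)$. The main examples are $\Gamma=X^{\ast}$, and a dual Banach space $X$ with $Q=\{\Vert\cdot\Vert\}$ and $\Gamma$ its predual. In both examples $\omega$-compact sets are $\tau$-bounded. A set $K\subset X$ is \emph{star-shaped} with center $a\in K$ if it contains the segment from $a$ to each of its points.

The fixed point properties of $S$ mentioned in the introduction are as follows (see \cite{LaZh1, LaZh4}).

\begin{enumerate}
\item[$(G)$:] \textit{$F(S)\neq\emptyset$ for every $Q$-nonexpansive dynamical system $(S,(K,\mathrm{weak}))$ with $K$ weakly compact and convex in a locally convex space.}
\item[$(F)$:] \textit{The same holds for those systems that are quasi-equicontinuous.}
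\item[$(F_{\ast})$:] \textit{$F(S)\neq\emptyset$ for every norm nonexpansive continuous system $(S,(K,\mathrm{weak}^{\ast}))$ with $K$ weak$^{\ast}$ compact and convex in a dual Banach space.}
\end{enumerate}

Properties $(G^{\ast})$ and $(F^{\ast})$ are the restrictions of $(G)$ and $(F)$ to continuous systems.

\section{Nonexpansive actions in locally convex spaces}

Our main tool is a construction of invariant means with small variance. It involves no topology. Let $S$ act on a set $K$, and let $A$ be a subalgebra of $\ell^{\infty}(K)$ that contains the constants and satisfies $f\circ s\in A$ for $f\in A$, $s\in S$. A mean $\mu$ on $A$ is \emph{invariant} if $\mu(f\circ s)=\mu(f)$ for all such $f$ and $s$. For any mean $\mu$ on $A$ and $f\in A$ put
\begin{equation*}
f_{\mu}(s)=\mu(f\circ s),\qquad \Var_{\mu}(f)=\mu(f^{2})-\mu(f)^{2}.
\end{equation*}
For $t\in S$ and $b\in\mathbb{R}$ we have
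\begin{gather}
L_{t}f_{\mu}=(f\circ t)_{\mu},\label{shift}\\
\mu\big((f-b)^{2}\big)=\Var_{\mu}(f)+(\mu(f)-b)^{2}.\label{bias}
\end{gather}

Suppose that $m$ is a LIM on an admissible space $Y$ which contains $f_{\mu}$ for every $f\in A$ and every mean $\mu$ on $A$. Let $a\in K$, and let $c_{n}:K\rightarrow K$, $n\geq1$, be maps with $f\circ c_{n}\in A$ for all $f\in A$. Define means on $A$ by
\begin{equation}\label{rec}
\mu_{0}=\delta_{a},\qquad \mu_{n}(f)=m_{s}\big[\mu_{n-1}(f\circ s\circ c_{n})\big]\quad(n\geq1).
\end{equation}
The function in brackets is $f_{\lambda}$, where $\lambda$ is the mean $g\mapsto\mu_{n-1}(g\circ c_{n})$. Hence it lies in $Y$, and $\mu_{n}$ is well defined. By \eqref{shift},
\begin{equation*}
\mu_{n}(f\circ t)=m(L_{t}f_{\lambda})=m(f_{\lambda})=\mu_{n}(f),
\end{equation*}
so $\mu_{n}$ is invariant for every $n\geq1$.

\begin{lemma}\label{var}
In this situation, let $d$ be a pseudometric on $K$ for which the action is nonexpansive. Suppose that there is $r\geq0$ such that
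\begin{equation}\label{contr}
d(c_{n}x,c_{n}y)\leq\Big(1-\frac{1}{n}\Big)d(x,y),\qquad d(c_{n}x,x)\leq\frac{r}{n}
\end{equation}
for all $x,y\in K$ and $n\geq1$. Then
\begin{equation*}
\Var_{\mu_{n}}(f)\leq\frac{r^{2}}{n}
\end{equation*}
for every $n\geq1$ and every $f\in A$ that is $1$-Lipschitz with respect to $d$.
\end{lemma}

\begin{proof}
We use induction on $n$, for all such $f$ at once. By \eqref{contr}, $d(x,c_{1}a)\leq d(x,c_{1}x)+d(c_{1}x,c_{1}a)\leq r$ for all $x$. Thus \eqref{bias} with $b=f(c_{1}a)$ gives $\Var_{\mu_{1}}(f)\leq r^{2}$.

Let $n\geq2$ and assume the assertion for $\mu=\mu_{n-1}$. Fix a $1$-Lipschitz $f\in A$ and put $b=\mu(f)$ and $g_{s}=f\circ s\circ c_{n}$ for $s\in S$. The function $g_{s}$ belongs to $A$ and is $(1-1/n)$-Lipschitz, so
\begin{equation*}
\Var_{\mu}(g_{s})\leq\Big(\frac{n-1}{n}\Big)^{2}\frac{r^{2}}{n-1}=\frac{(n-1)r^{2}}{n^{2}}.
\end{equation*}
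Since $\mu$ is invariant, $b=\mu(f\circ s)$. Therefore
\begin{equation*}
|\mu(g_{s})-b|=|\mu(f\circ s\circ c_{n}-f\circ s)|\leq\sup_{x\in K}d(c_{n}x,x)\leq\frac{r}{n}.
\end{equation*}
By \eqref{bias}, for every $s\in S$,
\begin{equation*}
\mu\big((g_{s}-b)^{2}\big)\leq\frac{(n-1)r^{2}}{n^{2}}+\frac{r^{2}}{n^{2}}=\frac{r^{2}}{n}.
\end{equation*}
The number $b$ does not depend on $s$. We can thus apply \eqref{rec} to $(f-b)^{2}\in A$ and obtain
\begin{equation*}
\Var_{\mu_{n}}(f)\leq\mu_{n}\big((f-b)^{2}\big)=m_{s}\big[\mu\big((g_{s}-b)^{2}\big)\big]\leq\frac{r^{2}}{n}.\qedhere
\end{equation*}
\end{proof}

To construct retractions we need to know how $\mu_{n}$ depends on the initial data.

\begin{lemma}\label{dep}
Under the assumptions of Lemma \ref{var}, let $\mu_{n}'$ be defined by \eqref{rec}, with the same $m$, from a point $a'$ and maps $c_{n}'$. Suppose that $d(c_{n}x,c_{n}'x)\leq d(a,a')/n$ for all $x\in K$ and $n\geq1$. Then
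\begin{equation*}
|\mu_{n}(f)-\mu_{n}'(f)|\leq k\,d(a,a')
\end{equation*}
for all $n\geq0$, $k\geq0$ and all $k$-Lipschitz $f\in A$.
\end{lemma}

\begin{proof}
The case $n=0$ is clear. If the assertion holds for $n-1$, then for every $s\in S$,
\begin{align*}
|(\mu_{n-1}-\mu_{n-1}')(f\circ s\circ c_{n})|&\leq k\Big(1-\frac{1}{n}\Big)d(a,a'),\\
|\mu_{n-1}'(f\circ s\circ c_{n}-f\circ s\circ c_{n}')|&\leq\frac{k}{n}\,d(a,a').
\end{align*}
Hence the two functions of $s$ whose means are $\mu_{n}(f)$ and $\mu_{n}'(f)$ differ by at most $k\,d(a,a')$.
\end{proof}

We are ready for the main theorem. Here $X$, $Q$ and $\omega$ are as in Section 2.

\begin{theorem}\label{Main}
Let $K\subset X$ be $\tau$-bounded, $\omega$-compact and star-shaped, and let $(S,(K,\omega))$ be a $Q$-nonexpansive dynamical system. Let $Y$ be an admissible space that contains the function
\begin{equation*}
f_{\mu}(s)=\int_{K}f(sx)\,d\mu(x)
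\end{equation*}
for all $f\in C(K,\omega)$ and $\mu\in P(K,\omega)$. If $Y$ has a LIM, then $F(S)\neq\emptyset$.

If, in addition, $K$ is convex, then there is a $Q$-nonexpansive retraction $R$ of $K$ onto $F(S)$ such that $R(C)\subset C$ for every $\omega$-closed convex $S$-invariant set $C\subset K$.
\end{theorem}

\begin{proof}
Put $A=C(K,\omega)$. Fix a LIM $m$ on $Y$ and a free ultrafilter $\mathcal{U}$ on $\mathbb{N}$. For a center $a$ of $K$, the maps
\begin{equation*}
c_{n}^{a}x=\Big(1-\frac{1}{n}\Big)x+\frac{1}{n}a
\end{equation*}
send $K$ into $K$ and are $\omega$-continuous. Let $\mu_{n}^{a}$ be the means given by \eqref{rec} and put $\mu^{a}(f)=\lim_{\mathcal{U}}\mu_{n}^{a}(f)$ for $f\in A$. Then $\mu^{a}$ is an invariant Radon probability measure on $(K,\omega)$.

Let $p\in Q$. Condition \eqref{contr} holds with $d(x,y)=p(x-y)$ and $r=\sup_{x\in K}p(x-a)<\infty$. The restriction to $K$ of any $\varphi\in\Gamma_{p}$ belongs to $A$ and is $1$-Lipschitz for $d$. By Lemma \ref{var},
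\begin{equation*}
\Var_{\mu^{a}}(\varphi)=\lim_{\mathcal{U}}\Var_{\mu_{n}^{a}}(\varphi)=0.
\end{equation*}
Being continuous, $\varphi$ is constant on the support of $\mu^{a}$. The measure $\mu^{a}$ does not depend on $p$, and $\bigcup_{p\in Q}\Gamma_{p}$ separates points by \eqref{norming}. Hence the support is a single point, which we call $Ra$. Invariance of $\mu^{a}=\delta_{Ra}$ says that $f(sRa)=f(Ra)$ for all $f\in A$ and $s\in S$. Thus $Ra\in F(S)$.

Now let $K$ be convex, so that $R$ is defined on all of $K$. Since $c_{n}^{a}x-c_{n}^{a'}x=(a-a')/n$, Lemma \ref{dep} gives
\begin{equation*}
\varphi(Ra-Ra')=\lim_{\mathcal{U}}\big(\mu_{n}^{a}(\varphi)-\mu_{n}^{a'}(\varphi)\big)\leq p(a-a')
\end{equation*}
for $\varphi\in\Gamma_{p}$. By \eqref{norming}, $R$ is $Q$-nonexpansive.

Finally, let $C\subset K$ be $\omega$-closed, convex and $S$-invariant, and let $a\in C$. If $f\in A$ vanishes on $C$, then so does $f\circ s\circ c_{n}^{a}$. By induction, $\mu_{n}^{a}(f)=0$ for all $n$ and all such $f$. Hence $f(Ra)=0$, and Urysohn's lemma shows that $Ra\in C$. For $a\in F(S)$ we may take $C=\{a\}$, which gives $Ra=a$.
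\end{proof}

The assumption on $Y$ is satisfied in the usual situations. For point masses $\mu$, parts (i)--(iii) of the next lemma are \cite[Lemma 5.1]{LaTa}, \cite[Lemma 3.2]{LaZh1} and \cite[Lemma 3.1]{La}. We need arbitrary measures, so we include the proof.

\begin{lemma}\label{spaces}
Let $(S,K)$ be a dynamical system with $K$ compact, $f\in C(K)$ and $\mu\in P(K)$.
\begin{enumerate}[\upshape(i)]
\item If the system is continuous, then $f_{\mu}\in LUC(S)$.
\item If it is quasi-equicontinuous, then $f_{\mu}\in WAP(S)$.
\item If it is equicontinuous, then $f_{\mu}\in AP(S)$.
\item If $g_{\nu}$ is continuous for all $g\in C(K)$ and $\nu\in P(K)$, then $f_{\mu}\in WLUC(S)$. This is always the case when $S$ is a $k$-space, for instance when $S$ is first countable or locally compact.
\end{enumerate}
\end{lemma}

\begin{proof}
The map $\theta:S\rightarrow C(K)$, $\theta(s)=f\circ s$, is bounded and continuous for pointwise convergence. The operator $U:C(K)\rightarrow\ell^{\infty}(S)$, $Ug=g_{\mu}$, is linear and bounded. We have $f_{\mu}=\mu\circ\theta$ and, by \eqref{shift}, $L_{s}f_{\mu}=U\theta(s)$.

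(i) Joint continuity and compactness of $K$ make $\theta$ norm continuous. Hence $f_{\mu}$ is continuous and $s\mapsto L_{s}f_{\mu}$ is norm continuous.

(ii) The set $W=\{f\circ e:e\in E(S,K)\}\subset C(K)$ is bounded and pointwise compact, and it contains $\theta(S)$. By (Gr1), $W$ is weakly compact and $\theta$ is weakly continuous. So $f_{\mu}$ is continuous, and its left translates lie in the weakly compact set $U(W)$.

(iii) By (ii), $f_{\mu}$ is continuous. By the Arzel\`{a}--Ascoli theorem $\theta(S)$ is relatively norm compact, and hence so is $U\theta(S)$.

(iv) Let $\eta$ be a mean on $C(S)$. The formula $\nu(g)=\eta(g_{\mu})$ defines $\nu\in P(K)$, and $\eta(L_{s}f_{\mu})=\nu(f\circ s)=f_{\nu}(s)$ is continuous in $s$. Since the means span $C(S)^{\ast}$, we get $f_{\mu}\in WLUC(S)$. For the last assertion, let $H\subset S$ be compact. By (Gr1) applied to $\theta(H)$, the restriction of $\theta$ to $H$ is weakly continuous, so $f_{\mu}$ is continuous on $H$. If $S$ is a $k$-space, it follows that $f_{\mu}$ is continuous, and this holds for all $f$ and $\mu$.
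\end{proof}

The theorems in \cite{Wi} require only that $Y$ contain the functions $f_{x}(s)=f(sx)$, $x\in K$. We now show that for the sets considered there this is equivalent to our assumption. An $\omega$-compact set $K$ is \emph{fragmented} if for all $p\in Q$ and $\delta>0$ each nonempty subset of $K$ has a nonempty relatively $\omega$-open subset of $p$-diameter at most $\delta$. Weakly compact subsets of locally convex spaces are fragmented \cite[Proposition 3.5]{Me}. So are weak$^{\ast}$ compact convex sets with the Radon--Nikod\'{y}m property \cite[Theorem 4.2.13]{Bo}.

\begin{lemma}\label{frag}
Let $K$ be $\omega$-compact and fragmented, and let $(S,(K,\omega))$ be a $Q$-nonexpansive dynamical system. For $f\in C(K,\omega)$ and $\mu\in P(K,\omega)$, the function $f_{\mu}$ lies in the norm closed convex hull of $\{f_{x}:x\in K\}$.
\end{lemma}

\begin{proof}
Let $\varepsilon>0$. The function $f$ is uniformly continuous for $\omega$, and $\omega$ is coarser than $\tau$. So there are $p\in Q$ and $\delta>0$ such that $|f(x)-f(y)|\leq\varepsilon$ whenever $x,y\in K$ and $p(x-y)\leq\delta$. By nonexpansiveness, $\Vert f_{x}-f_{y}\Vert_{\infty}\leq\varepsilon$ for such $x,y$.

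Every Borel set $B$ of positive measure contains a Borel set of positive measure and $p$-diameter at most $\delta$. Indeed, choose a compact $B'\subset B$ with $\mu(B')>0$, and let $Z\subset B'$ be the support of the restriction of $\mu$ to $B'$. All nonempty relatively open subsets of $Z$ have positive measure, and one of them has $p$-diameter at most $\delta$.

A maximal disjoint family $\{B_{i}\}$ of Borel sets of positive measure and $p$-diameter at most $\delta$ is therefore countable, and $\sum_{i}\mu(B_{i})=1$. Choosing $x_{i}\in B_{i}$, we get $\Vert f_{\mu}-\sum_{i}\mu(B_{i})f_{x_{i}}\Vert_{\infty}\leq\varepsilon$.
\end{proof}

Thus \cite[Theorems 3.3 and 4.2]{Wi} follow from Theorem \ref{Main} and remain true for star-shaped sets. In \cite[Theorem 3.5]{Wi}, property $(G)$ is derived from a LIM on the space $LMC(S)\supset WLUC(S)$ of left multiplicatively continuous functions, and it is suggested that $WLUC(S)$ should suffice. This is indeed so.

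\begin{theorem}\label{WLUC}
Suppose that $WLUC(S)$ has a LIM. Then every $Q$-nonexpansive dynamical system $(S,(K,\omega))$ with $K$ bounded, $\omega$-compact, star-shaped and fragmented has a fixed point. In particular, $S$ has property $(G)$.
\end{theorem}

\begin{proof}
The functions $f_{x}$ are continuous because the action is separately continuous. By Lemma \ref{frag} all functions $f_{\mu}$ are continuous, and by Lemma \ref{spaces}(iv) they belong to $WLUC(S)$. Apply Theorem \ref{Main}.
\end{proof}

One cannot go further and replace $WLUC(S)$ by $WAP(S)$. Among the implications $(G)\Rightarrow(F)\Rightarrow(E)\Rightarrow(D)$ of \cite[Problem 1]{LaZh4}, the second is not reversible \cite{LaZh1} and the third is \cite{Wi}. The following example decides the first.

\begin{theorem}\label{FG}
There is a countable discrete semigroup $S$ such that $WAP(S)$ has a LIM and $S$ has neither $(G)$ nor $(G^{\ast})$. Consequently, $(F)\not\Rightarrow(G)$ and $(F^{\ast})\not\Rightarrow(G^{\ast})$.
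\end{theorem}

\begin{proof}
Let $K$ be the closed unit ball of $\ell^{2}$, let $e_{1},e_{2},\ldots$ be the standard basis, and put $e_{0}=0$. Define self-maps of $K$ by
\begin{equation*}
z_{j}(x)=e_{j}\quad(j\geq0),\qquad u_{j,n}(x)=\Big(\max_{1\leq i\leq n}|x_{i}|\Big)e_{j}\quad(j,n\geq1).
\end{equation*}
They are nonexpansive and weakly continuous. Let $S$ be the set of these maps. We have $z_{j}s=z_{j}$ for all $s\in S$, and
\begin{equation*}
u_{j,n}z_{k}=\begin{cases}z_{j}&\text{if }1\leq k\leq n,\\ z_{0}&\text{otherwise,}\end{cases}
\qquad
u_{j,n}u_{k,l}=\begin{cases}u_{j,l}&\text{if }k\leq n,\\ z_{0}&\text{otherwise.}\end{cases}
\end{equation*}
Thus $S$ is a semigroup, and we give it the discrete topology. The maps $z_{0}$ and $z_{1}$ have no common fixed point, so $(G)$ and $(G^{\ast})$ fail.

If $h\in WAP(S)$ and $j\geq1$, then (Gr2) gives
\begin{equation*}
h(z_{0})=\lim_{n}\lim_{k}h(u_{j,n}z_{k})=\lim_{k}\lim_{n}h(u_{j,n}z_{k})=h(z_{j}).
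\end{equation*}
Each product $sz_{0}$ is one of the maps $z_{j}$, $j\geq0$. Hence $L_{s}h(z_{0})=h(z_{0})$, that is, $\delta_{z_{0}}$ is a LIM on $WAP(S)$. By Theorem \ref{Main} and Lemma \ref{spaces}(ii), $S$ has $(F)$ and therefore $(F^{\ast})$.
\end{proof}

\section{Nonexpansive actions in dual Banach spaces}

We turn to Lau's problem. Wi\'{s}nicki showed that it would have a positive answer if every Radon probability measure on a weak$^{\ast}$ compact set had nonempty norm support, that is, a point all of whose norm balls have positive measure. He asked whether the norm support can be empty \cite[Question 4.9]{Wi}. It can. The point masses in $C(\mathbb{T})^{\ast}$ form a weak$^{\ast}$ compact copy of the circle $\mathbb{T}$ in which distinct points are at distance $2$, so all balls of radius $1$ have Haar measure zero. This set is also minimal for the rotations, and it is not norm compact. Theorem \ref{Main} does not depend on norm supports, and it gives the complete answer.

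\begin{theorem}\label{Lau}
For a semitopological semigroup $S$ the following are equivalent.
\begin{enumerate}[\upshape(a)]
\item $LUC(S)$ has a LIM.
\item $S$ has property $(F_{\ast})$.
\item Every norm nonexpansive continuous system $(S,(K,\mathrm{weak}^{\ast}))$ on a weak$^{\ast}$ compact star-shaped subset $K$ of a dual Banach space has a fixed point. If $K$ is convex, then $F(S)$ is a nonexpansive retract of $K$.
\end{enumerate}
\end{theorem}

\begin{proof}
(a)$\Rightarrow$(c). A weak$^{\ast}$ compact set is norm bounded. By Lemma \ref{spaces}(i), Theorem \ref{Main} applies with $Q=\{\Vert\cdot\Vert\}$, $\omega$ the weak$^{\ast}$ topology and $Y=LUC(S)$.

(c)$\Rightarrow$(b) is trivial.

(b)$\Rightarrow$(a). This implication is well known (see \cite{LaZh4}), and we recall the argument for later use. For an admissible $Y$, the set $M(Y)$ of means is weak$^{\ast}$ compact and convex in $Y^{\ast}$. The formula $s\eta=\eta\circ L_{s}$ defines an action of $S$ on $M(Y)$ by weak$^{\ast}$ continuous nonexpansive maps, and its fixed points are the left invariant means. If $Y\subset LUC(S)$, the action is jointly continuous, since
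\begin{equation*}
|(s'\eta')(h)-(s\eta)(h)|\leq\Vert L_{s'}h-L_{s}h\Vert_{\infty}+|(\eta'-\eta)(L_{s}h)|
\end{equation*}
for $h\in Y$. It remains to take $Y=LUC(S)$.
\end{proof}

The other function spaces are characterized in the same way. The implications from invariant means to fixed points in (i)--(iii) below were obtained in \cite[Section 4]{Wi} for sets with the Radon--Nikod\'{y}m property and in duals of $M$-embedded spaces.

\begin{theorem}\label{others}
Consider norm nonexpansive dynamical systems $(S,(K,\mathrm{weak}^{\ast}))$ on weak$^{\ast}$ compact convex subsets of dual Banach spaces.
\begin{enumerate}[\upshape(i)]
\item $AP(S)$ has a LIM if and only if every equicontinuous system has a fixed point.
\item $WAP(S)$ has a LIM if and only if every quasi-equicontinuous system has a fixed point.
\item $WAP(S)\cap LUC(S)$ has a LIM if and only if every continuous quasi-equicontinuous system has a fixed point.
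\item If $S$ is a $k$-space, then $WLUC(S)$ has a LIM if and only if every system has a fixed point.
\end{enumerate}
In each case, when the mean exists, $F(S)$ is a nonexpansive retract of $K$.
\end{theorem}

\begin{proof}
Fixed points and retractions are supplied by Theorem \ref{Main} and Lemma \ref{spaces}. For the converse, let $Y$ be the space in question. We check that the action on $M(Y)$ is of the required type.

If $h\in WAP(S)$, the weak and pointwise topologies agree on the weak closure of $\{L_{s}h:s\in S\}$, and $s\mapsto L_{s}h$ is pointwise continuous. Hence $Y\subset WLUC(S)$ in all four cases, and the action is separately continuous. If $Y=AP(S)$ and $h\in Y$, the functions $\eta\mapsto\eta(L_{s}h)$, $s\in S$, form a relatively norm compact subset of $C(M(Y))$. Thus the system is equicontinuous. Next let $Y\subset WAP(S)$, and let $e$ be the pointwise limit of translations by a net $(s_{\alpha})$. For $h\in Y$ the net $(L_{s_{\alpha}}h)$ has a weak cluster point $g\in Y$, and $(e\eta)(h)=\eta(g)$ for all $\eta\in M(Y)$. Thus $e$ is continuous. Joint continuity in case (iii) was verified in the preceding proof.
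\end{proof}

Borzdy\'{n}ski \cite{Bor} proved his theorem on elementary amenable groups for actions on weak$^{\ast}$ closed nonexpansive retracts of weak$^{\ast}$ compact convex sets. Such a retract need not be star-shaped, and the retraction need not be weak$^{\ast}$ continuous. We can still apply Lemma \ref{var}, now to the algebra of all bounded functions. This also yields a statement that needs neither compactness nor weak$^{\ast}$ continuity.

\begin{theorem}\label{retract}
Let $C$ be a convex subset of a Banach space $X$, and let $K\subset C$ be a bounded nonexpansive retract of $C$. Suppose that a left amenable discrete semigroup $S$ acts on $K$ by nonexpansive maps.
\begin{enumerate}[\upshape(i)]
\item There is a net $(x_{\alpha})$ in $K$ such that $sx_{\alpha}-x_{\alpha}\rightarrow0$ weakly for every $s\in S$.
\item If $X$ is a dual space, $K$ is weak$^{\ast}$ closed and the translations are weak$^{\ast}$ continuous, then $F(S)$ is a nonempty nonexpansive retract of $C$.
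\end{enumerate}
\end{theorem}

\begin{proof}
Let $\rho:C\rightarrow K$ be a nonexpansive retraction and $r=\diam K$. Take $A=\ell^{\infty}(K)$, $Y=\ell^{\infty}(S)$ and a LIM $m$ on $Y$. For $a\in K$ put
\begin{equation*}
c_{n}^{a}x=\rho\Big(\Big(1-\frac{1}{n}\Big)x+\frac{1}{n}a\Big),\qquad x\in K.
\end{equation*}
Since $\rho$ is nonexpansive and $\rho x=x$ on $K$, condition \eqref{contr} holds for the norm metric, and $\Vert c_{n}^{a}x-c_{n}^{a'}x\Vert\leq\Vert a-a'\Vert/n$. So Lemmas \ref{var} and \ref{dep} apply to the means $\mu_{n}^{a}$ defined by \eqref{rec}.

(i) Fix $a\in K$. Let $s_{1},\ldots,s_{k}\in S$, and let $\varphi_{1},\ldots,\varphi_{k}$ lie in the unit ball of $X^{\ast}$. For $n\geq1$, the $1$-Lipschitz functions $\varphi_{i}$ and $\varphi_{i}\circ s_{i}$ have the same $\mu_{n}^{a}$-mean, and each has variance at most $r^{2}/n$. Consequently,
\begin{equation*}
\inf_{x\in K}\sum_{i=1}^{k}\varphi_{i}(s_{i}x-x)^{2}\leq\sum_{i=1}^{k}\mu_{n}^{a}\big((\varphi_{i}\circ s_{i}-\varphi_{i})^{2}\big)\leq\frac{4kr^{2}}{n}.
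\end{equation*}
Thus the infimum is zero. For each finite set of pairs $(s_{i},\varphi_{i})$ and each $\varepsilon>0$, choose a point at which the sum is less than $\varepsilon$. These points form the required net.

(ii) The set $K$ is weak$^{\ast}$ compact. Fix a free ultrafilter $\mathcal{U}$ on $\mathbb{N}$, and let $\mu^{a}$ be the restriction of $\lim_{\mathcal{U}}\mu_{n}^{a}$ to $C(K,\mathrm{weak}^{\ast})$. Since the translations are weak$^{\ast}$ continuous, $\mu^{a}$ is an invariant Radon probability measure. By Lemma \ref{var}, every functional from the predual has variance zero. As in the proof of Theorem \ref{Main}, $\mu^{a}=\delta_{Ra}$ with $Ra\in F(S)$, and $R$ is nonexpansive by Lemma \ref{dep}. If $a\in F(S)$, then $sc_{n}^{a}a=a$ for all $s$ and $n$, so $\mu_{n}^{a}=\delta_{a}$ by induction and $Ra=a$. Hence $R\circ\rho$ is a nonexpansive retraction of $C$ onto $F(S)$.
\end{proof}

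In \cite{Bor} the class $\mathcal{W}$ is defined to consist of the discrete groups for which the conclusion of (ii) holds whenever $C$ is weak$^{\ast}$ compact, and it is left open whether $\mathcal{W}$ is larger than the class of elementary amenable groups. Theorems \ref{Lau} and \ref{retract} show that $\mathcal{W}$ is exactly the class of amenable groups.

We close with a question on separately continuous actions. Mitchell \cite{Mi} characterized a LIM on $WLUC(S)$ by fixed points of separately continuous affine actions. We have proved the nonexpansive analogue when $K$ is fragmented (Theorem \ref{WLUC}) or $S$ is a $k$-space (Theorem \ref{others}). Both assumptions serve only to make the functions $f_{\mu}$ continuous, and we do not know whether they are needed for the conclusion.

\begin{quest}
Suppose that $WLUC(S)$ has a LIM. Does every separately weak$^{\ast}$ continuous nonexpansive action of $S$ on a weak$^{\ast}$ compact convex subset of a dual Banach space have a fixed point?
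\end{quest}

\end{document}
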